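\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\renewcommand{\t}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ch}{ch}

\title[Character Varieties in Arbitrary Characteristic]{Character Varieties of Abelian Groups in Arbitrary Characteristic}
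\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group with a maximal torus $\T$ and Weyl group $W$. We prove that every $W$-invariant function on $\T^3$ extends to a conjugation invariant function on $G^3$, over the integers and hence over every field, bad characteristics included. Consequently, the component $X_G^0(\Z^N)$ of the character variety of $\Z^N$ is isomorphic to $\T^N/W$ for $N\leq 3$, for all $G$ and in all characteristics. We prove the same for every $N$ for all groups of types $A,B,C,D$ and $G_2$. For $E_8$ the extension property fails at $N=4$ over every field. The main tool is an action of the affine braid group on coherent sheaves on Grothendieck's resolution of the group $G$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$, with a maximal torus $\T$ and Weyl group $W$. The inclusion of $\T^N$ into the set of commuting $N$-tuples in $G$ induces a finite map
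$$\chi:\T^N/W\to X_G(\Z^N)=\Hom(\Z^N,G)/\!/G,$$
whose image is denoted by $X^0_G(\Z^N)$. In characteristic zero, Sikora \cite{Si}, building on \cite{Th}, showed that this image is an irreducible component with normalization $\T^N/W$. He proved that it is isomorphic to $\T^N/W$ for $GL_n$, $SL_n$, $Sp_{2n}$ and $SO_n$, and asked about the remaining groups. We study this question with no assumption on the characteristic. The map $\chi$ is an isomorphism onto its image whenever the restriction map
\begin{equation}\label{e-res}
\res: k[G^N]^G\to k[\T^N]^W
\end{equation}
is onto, and in characteristic zero the converse holds too.

For $N=1$, (\ref{e-res}) is an isomorphism by the theorem of Chevalley and Steinberg, \cite[\S 6]{St1}. For $GL_n$ it is onto by the theory of multisymmetric functions, cf. \cite{Va}. In characteristic zero, the Lie algebra analogue of (\ref{e-res}) was shown to be onto by Joseph for $N=2$, \cite{Jo}, and by Hunziker for the classical types and $G_2$, \cite{Hu}. For scheme-theoretic versions in characteristic zero see \cite{CN} and, for $N=2$, \cite{LNY}.

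Our argument for $N=3$ is uniform in $G$ and never divides by an integer. Its tools come from the theory of exotic sheaves: the braid group action of Bezrukavnikov and Riche, \cite{BR}, the standard objects of \cite{Be}, and the Bott--Samelson objects of \cite{BM,MR}. Those papers deal with Lie algebras. In bad characteristic one cannot pass from the Lie algebra to the group, so we prove the group versions which we need. Positivity of the braid action was applied to traces, for another purpose, by Propp, \cite{Pr}. The step which connects these tools with (\ref{e-res}) is Proposition \ref{factor}.

\section{Main results}

\begin{theorem}[Proof in Sec. \ref{s_main} and \ref{s_E8}]\label{main}
Let $G$ be a split connected reductive group over $\Z$ and let $k$ be any commutative ring.\\
(1) The map (\ref{e-res}) is onto for $N\leq 3$.\\
(2) It is onto for every $N$ if all simple factors of $G$ have type $A,B,C,D$ or $G_2$.\\
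(3) The bound in (1) is optimal: if $G$ has a factor $E_8$, $N\geq 4$ and $k$ is a field, then (\ref{e-res}) is not onto.
\end{theorem}

Since (\ref{e-res}) factors through $k[X_G(\Z^N)]$, we obtain:

\begin{corollary}
In cases (1) and (2), $\chi:\T^N/W\to X^0_G(\Z^N)$ is an isomorphism over every algebraically closed field. In particular, $X^0_G(\Z^N)$ is normal. In case (3) and in characteristic zero, $\chi$ is not an isomorphism onto its image.
\end{corollary}

\begin{remark}
(1) $X^0_G(\Z^N)$ is an irreducible component in every characteristic. Indeed, it contains the non-empty open set on which the centralizer of the first generator is a maximal torus.

(2) Surjectivity of the Lie algebra version of (\ref{e-res}) over $\C$, for all $N$, is asserted without proof in the introduction to \cite{Te}, and it is stated in \cite[Prop. 6.3]{Ka}. By Proposition \ref{E8} it is false. (The injectivity claimed in \cite[Lemma 6.1]{Ka} fails for $\mathfrak{sl}_2$, where $(x,x)(y,y)-(x,y)^2$ restricts to zero.)
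\end{remark}

We do not settle the three remaining types when $N\geq 4$.

\begin{problem}
Is (\ref{e-res}) onto over $\Z$ for $F_4$, $E_6$, $E_7$ and all $N$?
\end{problem}

Parts (1) and (2) of Theorem \ref{main} follow from a statement about covariants of two variables. For a dominant weight $\lambda$, let $W_\lambda$ be its stabilizer, $M_\lambda$ the indecomposable tilting $G$-module of highest weight $\lambda$, and $v_\lambda\in M_\lambda$ a highest weight vector, cf. \cite[II.E]{Ja}.

\begin{theorem}[Proof in Sec. \ref{s_cov}]\label{cov}
Let $G$ be simple and simply-connected over an algebraically closed field $k$. For every dominant $\lambda$ and every $f\in k[\T^2]^{W_\lambda}$ there is a $G$-equivariant morphism $F:G^2\to \End(M_\lambda)$ such that
$$F(t_1,t_2)\,v_\lambda=f(t_1,t_2)\,v_\lambda\quad\text{for all } t_1,t_2\in\T.$$
\end{theorem}

\section{Sheaves on Grothendieck's resolution}\label{s_sheaves}

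In Sections \ref{s_sheaves}--\ref{s_cov}, $G$ and $k$ are as in Theorem \ref{cov}. Let $\Lambda$ be the weight lattice, with a $W$-invariant Euclidean norm, and let $R=k[\T]$. Let $B=\T U$ be the Borel subgroup with the negative roots. For a set $I$ of simple reflections, let $P_I\supset B$ and $W_I$ be the corresponding parabolic subgroups, and let
$$Y_I=\{(g,xP_I): g\in xP_Ix^{-1}\}=G\times_{P_I}P_I.$$
Put $Y=Y_\emptyset$. We have projective maps $\pi_I:Y\to Y_I$ and $q_I:Y_I\to G$ with composition $\pi:Y\to G$. Elements of $R^{W_I}$ define $G$-invariant functions on $Y_I$, through the Levi quotient of $P_I$. Every $W_I$-invariant weight $\nu$ defines an equivariant line bundle $\cO(\nu)$ on $Y_I$.

Let $\cD_I$ be the bounded derived category of $G$-equivariant coherent sheaves on $Y_I$ and let $\cD=\cD_\emptyset$. All functors are derived and all morphisms are equivariant. The varieties $Y_I$ are smooth, have the dimension of $G$, and have equivariantly trivial canonical bundles. By Grothendieck duality, $\pi_I^*$ is both left and right adjoint to $\pi_{I*}$, and $\pi_{I*}$ commutes with taking duals. In particular, the functors
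$$\Xi_I=\pi_I^*\pi_{I*}\quad\text{and}\quad \Xi=\pi^*\pi_*$$
are self-adjoint.

An object $\cF\in\cD$ is the same as a complex of $B$-equivariant $k[B]$-modules. Its derived restriction to $\T\subset B$ splits under $\T$ as $\bigoplus_\nu\cF_\nu$, where the $\cF_\nu$ are perfect complexes of $R$-modules. We call $\nu$ a \emph{weight} of $\cF$ if $\cF_\nu\neq0$. The weights of an object of $\cD_I$ are those of its pullback to $Y$. Let $\cD_{<r}\subset\cD$ consist of the objects all of whose weights have norm $<r$.

\begin{lemma}\label{weights}
(1) Every $\cF\in\cD$ is an iterated extension of the objects $\cF_\nu\otimes_R\cO(\nu)$. Hence $\cD_{<r}$ is the thick subcategory generated by the $\cO(\nu)$ with $|\nu|<r$.\\
(2) $\Hom(\cD_{<|\nu|},\cO(\nu))=0$ for dominant $\nu$, and $\Hom(\cO(\nu),\cD_{<|\nu|})=0$ for antidominant $\nu$.
\end{lemma}

\begin{proof}
The weights of $k[B]$ are sums of positive roots, and its zero weight space is $R$.

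(1) Represent $\cF$ by a bounded complex of equivariant vector bundles $E$. As a graded module, each $E$ is isomorphic to $\bigoplus_\nu E_\nu\otimes_Rk[B]$. Filter it by the submodules generated by the weight spaces of height $\leq j$. This filtration is functorial, and it is $B$-stable since $U$ lowers heights. Its layers are sums of the bundles $E_\nu\otimes_R\cO(\nu)$.

(2) The group $\Hom(\cO(\nu),\cO(\xi)[i])$ is the space of $\T$-invariants in $H^i(U,k[B])\otimes k_{\xi-\nu}$. The Hochschild complex shows that it vanishes unless $\xi\leq\nu$. That inequality implies $|\xi|\leq|\nu|$ if $\xi$ is dominant, and $|\xi|\geq|\nu|$ if $\nu$ is antidominant.
\end{proof}

We write $\cF\equiv\cO(\nu)$ if these objects are isomorphic in $\cD/\cD_{<|\nu|}$. Recall that the quotient functor $\cD\to\cD/\cD_{<r}$ is fully faithful on the left orthogonal of $\cD_{<r}$, and also on its right orthogonal.

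\begin{lemma}\label{fibers}
The weights of $\pi_{I*}\cO(\xi)$ have norm $\leq|\xi|$. Those of norm $|\xi|$ lie in $W_I\xi$, and the corresponding components are projective $R$-modules in degree $0$. In particular, $\Xi_I$ preserves $\cD_{<r}$.
\end{lemma}

\begin{proof}
The derived fiber of $\pi_I$ over $(t,P_I)$, for $t\in\T$, is the derived intersection of the diagonal of $X=P_I/B$ with the graph of $t$. The fixed scheme $X^t$ is smooth. It is a disjoint union of flag varieties of the connected centralizer $H$ of $t$ in the Levi subgroup of $P_I$. The excess bundle of the intersection is the tangent bundle of $X^t$. Hence the fiber of $\pi_{I*}\cO(\xi)$ is computed by a $\T$-equivariant spectral sequence with the terms
$$H^j(X^t,\Omega^i\otimes\cO(\xi))\quad\text{in degree } j-i.$$

On a component of $X^t$, the bundle $\Omega^i\otimes\cO(\xi)$ is filtered by line bundles of weights $\xi'-\sigma$, where $\xi'\in W_I\xi$ and $\sigma$ is a sum of $i$ distinct positive roots of $H$. Choose $w\in W_H$ so that $\eta+\rho_H=w(\xi'-\sigma+\rho_H)$ is $H$-dominant. By the strong linkage principle, \cite[II.6.13--6.16]{Ja}, or by Bott's theorem in characteristic zero, the highest weight $\zeta$ of any composition factor of $H^j(\xi'-\sigma)$ satisfies $\zeta\leq\eta$, with equality only if $j=\ell(w)$. Furthermore, $w(\rho_H-\sigma)\leq\rho_H$, with equality only if the roots in $\sigma$ are the inversions of $w$, in which case $i=\ell(w)$. Thus $\zeta\leq w\xi'$, with equality only if $i=j$. Since $\zeta$ is $H$-dominant, $|\zeta|<|\xi|$ unless $\zeta=w\xi'$.

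Finally, a perfect complex whose fibers all lie in degree $0$ is a projective module.
\end{proof}

\begin{lemma}\label{free}
$\pi_{I*}\cO\simeq\cO^{\oplus|W_I|}$ in $\cD_I$.
\end{lemma}

\begin{proof}
Every non-empty closed $G$-stable subset of $Y_I$ contains a point $(t,P_I)$ with $t\in\T$. So Lemma \ref{fibers} shows that $\pi_{I*}\cO$ is a vector bundle. Its rank is $|W_I|$. Up to a unit of $R$, the Jacobian of $\pi_I$ is $J=\prod(1-e^{-\alpha})$, the product being over the positive roots of $W_I$. Hence the trace $\pi_{I*}\cO\to\cO$ of Grothendieck duality gives a pairing on $\pi_{I*}\cO$ whose restriction to $R$ is, up to that unit,
$$(f,f')\mapsto\sum_{w\in W_I}w(ff'/J).$$
The Levi subgroup has a simply-connected derived group. Therefore $R$ is free of rank $|W_I|$ over $R^{W_I}$ and this pairing is perfect, already over $\Z$, cf. \cite{St2}, \cite[1.6]{KL}. It follows that $R\otimes_{R^{W_I}}\cO\to\pi_{I*}\cO$ is a split injection of bundles of equal rank.
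\end{proof}

\section{The action of the affine braid group}

We consider functors $\cD\to\cD$ given by equivariant kernels on $Y\times Y$ supported on $Y\times_GY$, up to isomorphism of kernels. They commute with tensoring by $G$-modules. Let $\theta_\nu=\cO(\nu)\otimes-$.

Let $s$ be the reflection in a simple root $\alpha$ and let $\varpi$ be any weight with $\langle\varpi,\alpha^\vee\rangle=1$. Then $G/B$ is the space of lines $\ell$ in a homogeneous rank $2$ bundle $E$ on $G/P_s$, with $\ell=\cO(\varpi-\alpha)$ and $E/\ell=\cO(\varpi)$. Consider the $\mathbb P^1$-bundle over $Y$ formed by the triples $(g,\ell,\ell')$ with $g\ell=\ell$. If $d$ is the eigenvalue of $g$ on $E/\ell$, then $Y\times_{Y_s}Y$ is cut out in this bundle by the composition
$$\ell'\xrightarrow{\,g-d\,}\ell\longrightarrow E/\ell'.$$
So it is a Cartier divisor $Z+D$, where $Z$ is the zero scheme of the first arrow and the diagonal $D$ is that of the second. The kernel of $\Xi_s$ is $\cO_{Z+D}$. Let $T_s$ be the functor with the kernel $\cO_Z$. The kernel $\cO_Z(-D)$ gives $T_s'=\theta_{\varpi-\alpha}T_s\theta_{-\varpi}$. Since $\cO(-Z)=\ell'\otimes\ell^{-1}$ is trivial on $D$, we have triangles
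\begin{equation}\label{e-tri}
Id\to\Xi_s\to T_s,\qquad T'_s\to\Xi_s\to Id.
\end{equation}

\begin{lemma}\label{rank1}
(1) $T_s$ and $T_s'$ preserve $\cD_{<r}$. If $\langle\nu,\alpha^\vee\rangle\leq0$ then $T_s\cO(\nu)\equiv\cO(s\nu)$.\\
(2) $T_s\pi_s^*\simeq\pi_s^*\simeq T_s'\pi_s^*$.\\
(3) $T_s'=T_s^{-1}$. Hence $T_s\theta_{\varpi-\alpha}T_s=\theta_\varpi$ and $\pi_{s*}T_s\simeq\pi_{s*}$.
\end{lemma}

\begin{proof}
(1) Write $H_s(\nu)$ for the derived induction of $\nu$ from $B$ to $P_s$, regarded as a complex of bundles on $Y$. The resolution of $\cO_Z$ gives a triangle
$$\cO(\alpha-\varpi)\otimes H_s(\nu+\varpi-\alpha)\to H_s(\nu)\to T_s\cO(\nu).$$
All weights of the first two terms lie on the segment between $\nu$ and $s\nu$. So $T_s$ preserves $\cD_{<r}$, and by (\ref{e-tri}) so does $T_s'$. Let $n=\langle\nu,\alpha^\vee\rangle$. For $n=0$ the triangle gives $T_s\cO(\nu)\simeq\cO(\nu)$. For $n<0$ the first two terms lie in degree $1$. Their weights are $\nu+\alpha,\dots,s\nu$ and $\nu+\alpha,\dots,s\nu-\alpha$ respectively, each occurring once. Thus $T_s\cO(\nu)\equiv\cO(s\nu)$, and for $n=-1$ this is an isomorphism in $\cD$.

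(2) The cases $n=0$ and $n=-1$ give $T_s\cO\simeq\cO\simeq T_s'\cO$. Now use the projection formula.

(3) By the same formula, $T_s'\Xi_s\simeq\Xi_s$ as kernels. So the kernel of $T_s'T_s$ is the cone of a map $\cO_Z(-D)\to\cO_{Z+D}$. Its composition with the restriction to $D$ vanishes, since $D$ is integral and not contained in $Z$. Therefore this map is the inclusion multiplied by a function $f\in H^0(Z,\cO)=H^0(Y,\cO)$. The octahedral axiom gives a triangle of kernels which, applied to $\cO$, becomes
$$\operatorname{Cone}(\cO\xrightarrow{f}\cO)\to T_s'T_s\cO\to\cO.$$
As $T_s'T_s\cO\simeq\cO$, we see that $f\neq0$ and that $\cO/f$ embeds in $\cO$. So $f$ is a unit and $\theta_{\varpi-\alpha}T_s\theta_{-\varpi}T_s=Id$. This equation shows that $T_s$ has both a left and a right inverse. The last claim is adjoint to (2).
\end{proof}

\begin{proposition}
The functors $T_s$ satisfy the braid relations of $W$.
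\end{proposition}

\begin{proof}
Let $w=s_1\cdots s_m$ be reduced and let $n>0$. By Lemmas \ref{weights}(2) and \ref{rank1}, $T_{s_1}^{-1}\cdots T_{s_m}^{-1}\cO(n\rho)$ is right orthogonal to $\cD_{<|n\rho|}$ and is $\equiv\cO(nw\rho)$. Hence it does not depend on the reduced word, up to isomorphism. It remains to show that a kernel $\cK$ sending $\cO(n\rho)$ to $\cO(n\rho)$ for all $n>0$ is the structure sheaf of the diagonal.

The bundle $\cO(\rho)$ is ample relative to $\pi$. Taking $n\gg0$, we see that $\cK$ is a sheaf, flat over the first factor, with Hilbert polynomial $1$. So it is a line bundle $L$ on the graph of an equivariant map $\varphi:Y\to Y$ over $G$, and $L\otimes\varphi^*\cO(n\rho)\simeq\cO(n\rho)$. Thus $L$ is trivial and $\varphi^*\cO(\rho)\simeq\cO(\rho)$. For regular $t\in\T$ we have $\varphi(t,B)=(t,vB)$ for some $v\in W$, and comparing weights gives $v\rho=\rho$. Hence $\varphi$ is the identity on a dense set.
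\end{proof}

Clearly $T_s$ commutes with $\theta_\nu$ if $s\nu=\nu$. We have now verified all relations in Bernstein's presentation of the braid group of $\widetilde W=W\ltimes\Lambda$, \cite[\S 3.3]{Mac}. So there are equivalences $T_x$ for $x\in\widetilde W$, with $T_xT_y=T_{xy}$ whenever the lengths add up, and with $T_{t_\lambda}=\theta_\lambda$ for the translations by dominant $\lambda$. If $\lambda$ is dominant and $u$ is the shortest element of $W_\lambda u$, then $\ell(t_\lambda u)=\ell(t_\lambda)-\ell(u)$ by the length formula, \cite[\S 2.4]{Mac}. Therefore
\begin{equation}\label{e-length}
\theta_\lambda=T_{t_\lambda u}\,T_{u^{-1}}.
\end{equation}

The generator $T_{s_0}$ of the affine simple reflection is conjugate to some $T_s$ with $s\in W$. Indeed, either $s_0s$ has order $3$ for some $s$, or the Coxeter type is $\tilde A_1$ or $\tilde C_n$ and an element of length zero moves $s_0$ into $W$. We define $\Xi_{s_0}$ as the corresponding conjugate of $\Xi_s$. It is self-adjoint, and both (\ref{e-tri}) and $T_s^{-1}\Xi_s\simeq\Xi_s$ hold for $s=s_0$ as well.

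\section{Proof of Theorem \ref{cov}}\label{s_cov}

We begin with a standard fact from the theory of weight structures, cf. \cite{Bo}. Let $\cH$ be a class of objects in a triangulated category, closed under finite sums and such that $\Hom(\cH,\cH[i])=0$ for $i>0$. We call such a class \emph{negative}. Let $\cH^{[a,b]}$ consist of the iterated extensions whose layers lie in $\cH[a],\cH[a+1],\dots,\cH[b]$, starting from the subobject.

\begin{lemma}\label{neg}
Let $\cH$ be negative.\\
(1) $\cH^{[a,b]}$ is closed under extensions. Every object of the thick subcategory generated by $\cH$ is a summand of an object of some $\cH^{[a,b]}$.\\
(2) Let $a\leq0\leq b$ and $\Hom(\cH,\cG[i])=0$ for $i>0$. Then every morphism from an object of $\cH^{[a,b]}$ to $\cG$ factors through an object of $\cH^{[0,b]}$.
\end{lemma}

\begin{proof}
An extension with the subobject in $\cH[j]$ and the quotient in $\cH[i]$ splits when $j\geq i$. So layers can be sorted, which gives (1). Part (2) holds because $\Hom(\cH^{[a,-1]},\cG)=0$.
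\end{proof}

For antidominant $\nu$ and $u\in W$, put $\Delta_{u\nu}=T_u\cO(\nu)$. This object is left orthogonal to $\cD_{<|\nu|}$ and is $\equiv\cO(u\nu)$, so it depends only on $u\nu$. Let $\cS$ be the smallest class containing all $\Delta_\xi$ and closed under extensions, summands and the shift $[-1]$. Let
$$\cS'=\{\cG\in\cD:\Hom(\cS,\cG[1])=0\}.$$

\begin{lemma}\label{positive}
(1) Suppose that $\cF$ is left orthogonal to $\cD_{<r}$, that its weights have norm $\leq r$, and that $\cF_\xi$ is a projective module in degree $0$ whenever $|\xi|=r$. Then $\cF\in\cS$.\\
(2) The functors $T_x^{-1}$, $\Xi_I$ and $\Xi_{s_0}$ preserve $\cS$. The functors $T_x$, $\Xi_I$ and $\Xi_{s_0}$ preserve $\cS'$.
\end{lemma}

\begin{proof}
(1) Finitely generated projective $R$-modules are free, \cite{Sw}. By Lemma \ref{weights}(1), in $\cD/\cD_{<r}$ the object $\cF$ is an iterated extension of objects $\Delta_\xi$ with $|\xi|=r$. By full faithfulness on the left orthogonal, the same holds in $\cD$.

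(2) The second sentence is adjoint to the first. By Lemma \ref{fibers} and self-adjointness, $\Xi_I$ preserves $\cD_{<r}$ and its left orthogonal. Since $\Xi_I\Delta_\xi\simeq\Xi_I\cO(\xi)$ modulo $\cD_{<|\xi|}$, Lemma \ref{fibers} and (1) give $\Xi_I\Delta_\xi\in\cS$.

The object $T_y^{-1}\cO$ depends only on the coset $Wy$. Every such coset contains an element $t_\lambda u$ as in (\ref{e-length}), and $T_{t_\lambda u}^{-1}\cO=T_{u^{-1}}\cO(-\lambda)$. So the objects $T_y^{-1}\cO$ are exactly the $\Delta_\xi$. Elements of length zero permute them. Let $s$ be a simple reflection of $\widetilde W$. If $ys>y$ then $T_s^{-1}T_y^{-1}\cO=T_{ys}^{-1}\cO$. Otherwise $T_s^{-1}T_y^{-1}\cO=T_s^{-2}\cF$ for $\cF=T_{ys}^{-1}\cO$, and both $\cF$ and $T_s^{-1}\cF$ lie in $\cS$. The triangles
$$T_s^{-1}\cF\to\Xi_s\cF\to\cF,\qquad T_s^{-2}\cF\to\Xi_s\cF\to T_s^{-1}\cF$$
show that $T_s^{-2}\cF\in\cS$. So all $T_x^{-1}$ preserve $\cS$, and by (\ref{e-tri}) so does $\Xi_{s_0}$.
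\end{proof}

Let $\cV$ be the class of the bundles $V\otimes\cO_G$ for tilting $G$-modules $V$. Good filtrations are preserved by tensor products, \cite{Mat}, and $k[G]$ has one for the conjugation action, cf. \cite[II.4.20--4.21]{Ja}. Hence $\cV$ is negative and closed under tensor products and duals.

For dominant $\lambda$ with $W_\lambda=W_I$, the projection onto $v_\lambda$ defines a map $b:M_\lambda\otimes\cO\to\cO(\lambda)$ on $Y_I$. Complete its adjoint to a triangle
\begin{equation}\label{e-G}
\cG_\lambda\to M_\lambda\otimes\cO_G\to q_{I*}\cO(\lambda).
\end{equation}
The first part of the next lemma is a group analogue of a theorem of Broer, \cite{Br}.

\begin{lemma}\label{tilt}
(1) $\cG_\lambda$ and $\pi_*\cO(\lambda)$ are summands of objects of $\cV^{[0,n]}$ for some $n$.\\
(2) If $\cF\in\cS$ then $\pi_*\cF$ is a summand of an object of $\cV^{[-n,0]}$ for some $n$.\\
(3) $V\otimes\cO_Y\in\cS'$ for every tilting module $V$.
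\end{lemma}

\begin{proof}
(1) By Lemma \ref{free}, $\pi_*\cO(\lambda)$ is a sum of copies of $q_{I*}\cO(\lambda)$. By Lemma \ref{fibers}, the components of $q_{I*}\cO(\lambda)$ of norm $\geq|\lambda|$ are projective modules with weights $w\lambda$. Looking at a regular $t$, we see that each has rank one. The $w\lambda$-weight line of $M_\lambda$ injects into the fiber at every $t\in\T$, as evaluation at $(t,wP_I)$ shows. So all weights of $\cG_\lambda$ have norm $<|\lambda|$.

Let $\cV_{<r}\subset\cV$ consist of the objects with weights of norm $<r$. We claim that every object $\cG$ on $G$ with weights of norm $<r$ lies in the thick subcategory generated by $\cV_{<r}$. By Lemma \ref{free}, $\cG$ is a summand of $\pi_*\pi^*\cG$. The category $\cD_{<r}$ is generated by the objects $T_u^{-1}\cO(\mu)\equiv\cO(u^{-1}\mu)$, for $u\in W$ and dominant $\mu$ with $|\mu|<r$. Their direct images are $\pi_*\cO(\mu)$. The claim now follows from (\ref{e-G}) by induction over the discrete set of norms of weights.

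For $V\otimes\cO_G\in\cV_{<|\lambda|}$ and $i>0$, Lemma \ref{weights}(2) gives
$$\Hom(V\otimes\cO_G,\cG_\lambda[i])=\Hom(V\otimes\cO_G,M_\lambda\otimes\cO_G[i])=0.$$
By the claim and Lemma \ref{neg}, applied to $\cV_{<|\lambda|}$, the identity of $\cG_\lambda$ factors through an object of $\cV^{[0,n]}$. The statement about $\pi_*\cO(\lambda)$ follows from (\ref{e-G}).

(2) For antidominant $\nu$, the object $\pi_*\Delta_{u\nu}=\pi_*\cO(\nu)$ is dual to $\pi_*\cO(-\nu)$.

(3) follows from (2) by adjunction.
\end{proof}

\begin{proposition}\label{factor}
Let $w_0\in W$ be the longest element and let $\cF\in T_{w_0}^{-1}\cS$. Assume that $V\otimes\cG\in\cS'$ for all tilting modules $V$. Then every morphism $\cF\to\cG$ factors through $V\otimes\cO_Y$ for some tilting module $V$.
\end{proposition}

\begin{proof}
We first show that for every $\cG\in\cS'$ the unit $\cF\to\Xi\cF$ induces a surjection
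\begin{equation}\label{e-unit}
\Hom(\Xi\cF,\cG)\to\Hom(\cF,\cG).
\end{equation}
By adjunction, this says that every morphism $\cF\to\cG$ factors through an object in the image of $\pi^*$.

By Lemma \ref{positive}(2), both $\cF$ and $\Xi\cF$ lie in $\cS$. So both sides of (\ref{e-unit}) vanish when $\cF$ is replaced by $\cF[-1]$, and surjectivity passes to extensions and summands. We may therefore take $\cF=T_{w_0}^{-1}T_u\cO(\nu)$ with $\nu$ antidominant. This equals $T_v^{-1}\cO(\nu)$ for $v=u^{-1}w_0$. Since $T_v$ preserves $\cS'$ and $T_v\pi^*\simeq\pi^*$, we may even take $\cF=\cO(\nu)$.

The bundle $\cO(\nu)$ embeds into the trivial bundle with fiber $H^0(G/B,\cO(-\nu))^*$. This embedding is an isomorphism on the $\nu$-components, and it factors through the unit. So $R\to(\Xi\cO(\nu))_\nu$ is a split injection. By Lemmas \ref{fibers} and \ref{positive}(1), the cone of the unit lies in $\cS$. Hence (\ref{e-unit}) is onto.

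Now $\Hom(\Xi\cF,\cG)=\Hom(\pi_*\cF,\pi_*\cG)$. Since $\cO\in\cS$, our assumption on $\cG$ gives $\Hom(\cV,\pi_*\cG[i])=0$ for $i>0$. By Lemmas \ref{tilt}(2) and \ref{neg}(2), every morphism $\pi_*\cF\to\pi_*\cG$ factors through an object of $\cV$.
\end{proof}

A \emph{Bott--Samelson object} is a finite sum of objects obtained from $\cO$ by applying a sequence of functors $\Xi_s$, for simple reflections $s\in\widetilde W$, and $T_\omega$, for $\ell(\omega)=0$. By Lemmas \ref{positive}(2) and \ref{tilt}(3), every such object $\cT$ satisfies
\begin{equation}\label{e-BS}
\Xi_I\cT\in\cS\quad\text{and}\quad V\otimes\Xi_I\cT\in\cS'
\end{equation}
for all $I$ and all tilting $V$. By (\ref{e-tri}), the thick subcategory generated by the Bott--Samelson objects is stable under the braid group. It contains all $\cO(\nu)$, so it is $\cD$. Let $\cH_I$ be the class of the objects $\pi_{I*}\cT$. It is negative by (\ref{e-BS}), and it generates $\cD_I$ by Lemma \ref{free}.

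\medskip
\noindent{\bf Proof of Theorem \ref{cov}:}
Let $W_\lambda=W_I$ and $M=M_\lambda$. For $\cE\in\cD_I$, denote by $\cE_t$ the derived fiber at $(t,P_I)$. For $\phi\in\End(\cE)$, regular $t_1\in\T$ and any $t_2\in\T$, put
$$\ch(\phi)(t_1,t_2)=\sum_i(-1)^i\Tr\big(t_2\phi\mid H^i(\cE_{t_1})\big).$$

\emph{Step 1: every $f\in k[\T^2]^{W_I}$ is a linear combination of functions $\ch(\phi)$ with $\cE\in\cH_I$.}
The space $k[\T^2]^{W_I}$ is spanned by the sums
$$\sum_{w\in W_I/W_J}w(p\otimes e^\xi),$$
where $\xi$ is $I$-dominant with stabilizer $W_J$ in $W_I$, and $p\in R^{W_J}$. The map $Y_J\to Y_I$ is \'etale over $(t_1,P_I)$, with the fiber $W_I/W_J$. So the above sum is $\ch(\phi)$, where $\phi$ is the multiplication by $p$ on the direct image of $\cO(\xi)$ from $Y_J$.

By Lemma \ref{neg}(1), after adding a summand on which $\phi=0$, we may assume that $\phi$ acts on $\cE\in\cH_I^{[a,b]}$. Take a triangle $\cE'\to\cE\to\cE''$ with $\cE'\in\cH_I[a]$ and $\cE''\in\cH_I^{[a+1,b]}$. As $\Hom(\cE',\cE'')=0$, the map $\phi$ extends to an endomorphism of this triangle. By the long exact sequence of fibers, $\ch$ is additive. Step 1 follows by induction on $b-a$.

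So let $f=\ch(\phi)$, where $\phi$ acts on $\cE=\pi_{I*}\cT$.

\emph{Step 2: there are a tilting module $V$ and morphisms on $Y_I$,
$$\psi:M\otimes\cE\to\cO(\lambda)\otimes V,\qquad\epsilon:V\otimes\cO\to\cE,$$
such that $b\otimes\phi=(1\otimes\epsilon)\psi$.}
Regard $b\otimes\phi$ as a morphism $\beta:\cE(-\lambda)\to M^*\otimes\cE$. Let $w_I$ be the longest element of $W_I$ and let $u=w_Iw_0$. Objects pulled back from $Y_I$ are fixed by $T_{w_I}$, and $T_{u^{-1}}T_{w_I}=T_{w_0}$. Therefore, by (\ref{e-length}),
$$\pi_I^*(\cE(-\lambda))\simeq T_{w_I}^{-1}\theta_\lambda^{-1}\Xi_I\cT= T_{w_0}^{-1}T_{t_\lambda u}^{-1}\Xi_I\cT\in T_{w_0}^{-1}\cS.$$
By (\ref{e-BS}) and Proposition \ref{factor}, $\pi_I^*\beta$ factors through $V_0\otimes\cO_Y$ with $V_0$ tilting. Applying $\pi_{I*}$ and Lemma \ref{free}, we see that $\beta$ factors through $V_1\otimes\cO$, where $V_1=V_0^{\oplus|W_I|}$. Moving $M^*$ back to the source gives the claim with $V=M\otimes V_1$.

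\emph{Step 3.} The composition in the other order,
$$\psi(1\otimes\epsilon):M\otimes V\otimes\cO\to\cO(\lambda)\otimes V,$$
is adjoint to a morphism $M\otimes V\otimes\cO_G\to q_{I*}\cO(\lambda)\otimes V$. By Lemma \ref{tilt}(1), $\Hom(\cV,\cG_\lambda\otimes V[1])=0$. Hence this morphism lifts along (\ref{e-G}) to an endomorphism of $M\otimes V\otimes\cO_G$, that is, to an equivariant map $\Theta:G\to\End(M\otimes V)$. Taking the partial trace, define
$$F(g_1,g_2)=\Tr_V\big(\Theta(g_1)\cdot(1\otimes g_2)\big)\in\End(M).$$
This map is equivariant. For $t\in\T$, let $\psi_t:\cE_t\to V$ be $\psi(v_\lambda\otimes-)$. The maps $\psi_t$ and $\epsilon_t$ are $\T$-equivariant, and $\epsilon_t\psi_t=\phi_t$. By construction, the diagonal block of $\Theta(t)$ on $v_\lambda\otimes V$ is $\psi_t\epsilon_t$. The operator $F(t_1,t_2)$ commutes with $\T$, so it acts on $v_\lambda$ by the scalar
$$\Tr(t_2\psi_{t_1}\epsilon_{t_1})=\ch(\phi)(t_1,t_2)=f(t_1,t_2).$$
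This holds for regular $t_1$ and hence for all $t_1$.
\qed

\section{Proof of Theorem \ref{main}(1) and (2)}\label{s_main}

Let $Q$ be the cokernel of (\ref{e-res}) over $\Z$. The formation of $\Z[\T^N]^W$ commutes with base change, since orbit sums form a basis. So does that of $\Z[G^N]^G$, since $\Z[G^N]$ has a good filtration, cf. \cite[II.4.20--4.21, II.B]{Ja}. Hence the cokernel over $k$ is $Q\otimes k$. Moreover, $Q$ is a finite module over the finitely generated ring $(\Z[\T]^W)^{\otimes N}$, whose maximal ideals have finite residue fields. It is therefore enough to consider algebraically closed fields $k$.

Surjectivity of (\ref{e-res}) holds for tori and passes to products. It also passes from $G$ to $G/Z$ for a finite central subgroup scheme $Z$, since taking invariants under the translations by the diagonalizable group $Z^N$ is exact. So we may assume that $G$ is simple and simply-connected.

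Let $A^N_\lambda\subset k[\T^N]^{W_\lambda}$ consist of the functions by which equivariant morphisms $F:G^N\to\End(M_\lambda)$ act on $v_\lambda$. It is a subalgebra.

\begin{lemma}\label{lead}
Let $c\subset\Lambda$ be a coset of the root lattice. Assume that $A^N_\lambda=k[\T^N]^{W_\lambda}$ for all dominant $\lambda\in c$. Then every $W$-invariant $\sum_{\xi\in c}f_\xi\otimes e^\xi\in k[\T^N]\otimes k[\T]$ lies in the image of $\res$.
\end{lemma}

\begin{proof}
Let $\lambda$ be dominant of maximal norm with $f_\lambda\neq0$, and let $F$ act on $v_\lambda$ by $f_\lambda$. Subtracting the restriction of $\Tr(F(g_1,\dots,g_N)g_{N+1})$ removes the terms with $\xi\in W\lambda$. All other terms that change have $|\xi|<|\lambda|$. Now use induction.
\end{proof}

Theorem \ref{cov} and Lemma \ref{lead} prove part (1) for $N=3$. The case of smaller $N$ follows by setting variables equal to $1$.

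For part (2) we use the induction on the level from \cite{Si}, with elementary symmetric functions $e_m$ in place of power sums, as in \cite{Va}. Let $A$ be a commutative algebra with a basis containing $1$. Then
\begin{equation}\label{e-sym}
(A^{\otimes n})^{S_n}\ \text{is generated by the } e_m(a)\text{ for basis elements } a.
\end{equation}
Indeed, consider the orbit sum of a basis tensor whose factors other than $1$ are $a_1,\dots,a_r$, with multiplicities $n_1,\dots,n_r$. It differs from $\prod e_{n_j}(a_j)$ by orbit sums with fewer factors other than $1$.

\begin{lemma}\label{typeA}
If all components of the root system of $W_\lambda$ have type $A$, then $A^N_\lambda=k[\T^N]^{W_\lambda}$ for all $N$.
\end{lemma}

\begin{proof}
Let $W_\lambda=\prod S_{n_j}$. For each component, take the $W_\lambda$-orbit of the fundamental weight of one of its end nodes. These orbits define an equivariant surjection $\Lambda^{W_\lambda}\oplus\bigoplus\Z^{n_j}\to\Lambda$. It is injective on the root lattice of $\prod S_{n_j}$, so it maps orbit sums to orbit sums. By (\ref{e-sym}) for $A=k[\Z^N]$, the algebra $k[\T^N]^{W_\lambda}$ is generated by the functions $p(t_1^{a_1}\cdots t_N^{a_N})$ with $p\in R^{W_\lambda}$. These lie in $A^N_\lambda$ by Theorem \ref{cov}.
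\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(2):}
($A_n$, $G_2$) Lemma \ref{typeA} applies to every dominant $\lambda\neq0$, and $A_0^N$ is the image of $\res$. So the statement follows from Lemma \ref{lead} by induction on $N$.

($C_n$) Let $W'$ be the group of signed permutations and let $A\subset k[\Z^N]$ be the subalgebra with the basis $1$, $\gamma+\gamma^{-1}$. Then $k[\T^N]^{W'}=(A^{\otimes n})^{S_n}$. By (\ref{e-sym}), this algebra is generated by the functions $p(t_1^{a_1}\cdots t_N^{a_N})$ with $p\in k[\T]^{W'}$, and these extend by the case $N=1$. This settles $Sp_{2n}$. It also settles $SO_{2n+1}$ and the $W'$-invariants for $SO_{2n}$.

($B_n$, $D_n$) Consider the orbit sum of an $N$-tuple of weights of a spin group. If one of the weights is not in $\Z^n$, we may assume that it is the last one. All dominant weights outside $\Z^n$ satisfy the hypothesis of Lemma \ref{typeA}, so Lemma \ref{lead} applies. Otherwise the orbit sum comes from the special orthogonal group. It remains to treat $SO_{2n}$ and monomials $\gamma_1\otimes\dots\otimes\gamma_n$ with all $\gamma_i\in\Z^N$ non-trivial, since the other orbits are $W'$-stable.

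The $W'$-orbit of such a monomial splits into two $W$-orbits, and it is enough to extend the sum over one of them. So we may assume that no two $\gamma_i$ are inverse to each other. Let their distinct values have multiplicities $n_1,\dots,n_m$. Our orbit sum is obtained by a substitution of words from the orbit sum on $\T^m$ of $(\xi_1,\dots,\xi_m)$. Here $\xi_j\in\Z^n$ is the indicator vector of the $j$th block in a partition of $\{1,\dots,n\}$ into blocks of sizes $n_j$.

Let $\mu_a=(1^a,0^{n-a})$ and $M=\bigotimes_jM_{\mu_{n_j}}$. The quotient of $M_{\mu_a}$ by its weight spaces with coordinate sum $<a$ is the $B$-module $\bigwedge^ak^n$. So the wedge product gives a $B$-map $M\to k_{\mu_n}$, and hence a $G$-map $M\to H^0(G/B,\cO(\mu_n))$. Since $M$ is tilting, this lifts to $\sigma:M\to M_{\mu_n}$. The map $\sigma$ does not vanish on the line of multiweight $(\xi_1,\dots,\xi_m)$. Let $\sigma^t$ be its transpose under the contravariant self-duality of tilting modules, \cite[II.E.6]{Ja}. In the restriction of
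$$\Tr\big(\sigma^t\sigma\cdot(g_1\otimes\dots\otimes g_m)\big)$$
to $\T^m$, the tuple $(\xi_1,\dots,\xi_m)$ has a non-zero coefficient.

If a tuple $(\eta_1,\dots,\eta_m)$ occurs in this restriction, then $\eta_j\in\{0,\pm1\}^n$ has at most $n_j$ non-zero entries, and $\sum\eta_j$ is a weight of $M_{\mu_n}$. If the supports of the $\eta_j$ cover $\{1,\dots,n\}$, then they are disjoint and the number of entries $-1$ is even. The tuple is then $W$-conjugate to $(\xi_1,\dots,\xi_m)$. Otherwise its $W$-orbit is $W'$-stable, and its orbit sum extends by the previous case.
\qed

\section{Proof of Theorem \ref{main}(3)}\label{s_E8}

\begin{proposition}\label{E8}
For $E_8$, the map $\C[\g^4]^G\to\C[\t^4]^W$ is not onto in degree $16$.
\end{proposition}

\begin{proof}
Normalize the invariant form by $(\alpha,\alpha)=2$ for the roots, and identify $\t$ with $\t^*$. In degrees $<8$, the only $W$-invariants on $\t$ are polynomials in $(v,v)$. Hence
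\begin{equation}\label{e-design}
\sum_\alpha h(\alpha)p(\alpha)=0
\end{equation}
for every harmonic quartic $h$ and every quadratic form $p$. A quadratic form vanishing on all roots is zero. So (\ref{e-design}), applied to $\bar p$, gives:

($*$) \emph{a quadratic form which agrees with a harmonic quartic on the roots is zero.}

\emph{Step 1: the invariant.} Let $\cH$ be the space of $W$-invariant polynomials in $v_1,\dots,v_4\in\t$ which transform by $\det^4$ under $GL_4$ and are harmonic in $v_4$. Let $\delta$ be a quadruple of orthogonal roots. We claim that evaluation at $\delta$ is non-zero on $\cH$.

Use the standard coordinates, in which the roots lie in $\frac12\Z^8$. Let $\Omega$ be the Cayley $4$-form, \cite[Ch. IV]{HL}, written with coefficients $0,\pm1$ and invariant under a cyclic group $C_7\subset W$ permuting seven coordinates. Let $\Gamma=\det\big((v_i,v_j)\big)$ and
$$P=21\,\Omega^4-14\,\Omega^2\Gamma+\Gamma^2.$$
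For real orthonormal $v_1,v_2,v_3$, this is the function $21x^4-14x^2r^2+r^4$ of the projection of $v_4$ to their $5$-dimensional complement, where $x$ is a unit linear form and $r$ is the norm. So $P$ is harmonic in $v_4$. The sum of its translates over $W/C_7$ lies in $\cH$. The value of this sum at $\delta$ is congruent to $16^2|W|/7$ modulo $7$ in $\Z[\frac12]$. It is non-zero since $49\nmid|W|$.

Use the Hermitian product $\langle f,f'\rangle=(\bar f'(\partial)f)(0)$ on polynomials. On $\C[\g^4]$ it is invariant under $U(4)$ and under the compact form $K$ of $G$. Let $\Phi\in\cH$ represent evaluation at $\delta$. It is real and non-zero. Extend it to $\g^4$ by the orthogonal projection, and let $F$ be its $K$-average. Then $\langle f|_{\t^4},\Phi\rangle=\langle f,F\rangle$ for all $G$-invariant $f$. It is enough to prove that $F=0$.

\emph{Step 2: a Casimir identity.} Let $a$ run over an orthonormal basis of $\g$, and let $D_k$ be the differential in $v_k$. Put
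$$C_{ij}^{kl}f=\sum_a(D_kD_lf)([a,v_i],[a,v_j]).$$
By the Jacobi identity, $(C_{ij}^{kl}-C_{ij}^{lk})f$ is the product of $[v_i,v_j]$ with the image of $D_kD_lf\in\g\otimes\g$ under the bracket. This vanishes for $f=\Phi$, and hence for $f=F$. By $U(4)$-invariance,
$$\langle C_{ij}^{kl}F,F\rangle=\gamma\,(\delta_i^k\delta_j^l+\delta_i^l\delta_j^k)$$
for some $\gamma$. The Casimir element acts on $\g$ by $60$, and its diagonal action kills $F$. So $16\cdot60\,\langle F,F\rangle+20\gamma=0$. For the Casimir operator $C$ acting on $v_4$ alone, we get
\begin{equation}\label{e-144}
\langle CF,F\rangle=4\cdot60\,\langle F,F\rangle+2\gamma=144\,\langle F,F\rangle.
\end{equation}

Write $F=\sum F_\mu$ according to the isotypic components for the action on $v_4$. Each $F_\mu$ is $G$-invariant, so $\langle F_\mu,F_\mu\rangle=\Phi(\partial)F_\mu$. In Bourbaki's numbering, the dominant weights with Casimir eigenvalue $\leq144$ are
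$$0,\ \omega_8,\ \omega_1,\ \omega_7,\ 2\omega_8,\ \omega_2,$$
with eigenvalues $0,60,96,120,124,144$. The first five occur in $\g\otimes\g$.

\emph{Step 3: $F_\mu=0$ for these five weights.} Such an $F_\mu$ is a sum of pairings $(E(v_1,v_2,v_3),q(v_4))$ of covariants with values in $\g\otimes\g$, where $q$ is quartic. On $\t$ we have $q=q_0+\sum_\alpha q_\alpha\,e_\alpha\otimes e_{-\alpha}$, with $q_0\in\t\otimes\t$ and $(e_\alpha,e_{-\alpha})=1$. The skew part of $q_0$ vanishes, since by Solomon's theorem, \cite{So}, the coefficients of invariant $2$-forms have degree $\geq8$.

The quartics $q_\alpha$ and $q_0(\alpha,\alpha)$ are invariant under the stabilizer $W(E_7)$ of $\alpha$. Modulo $(v,v)$ they are therefore multiples of $(\alpha,v)^4$, with factors independent of $\alpha$. For a harmonic quartic $h$ it follows that $h(\partial)q_\alpha=c\,h(\alpha)$, and by ($*$) that $h(\partial)q_0=0$. Thus
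$$\Phi(\partial)(E,q)=c\sum_\alpha\Phi(\partial_1,\partial_2,\partial_3,\alpha)\,E(e_\alpha,e_{-\alpha}).$$
By $SL_4$-invariance, the operator in the $\alpha$th term differentiates only along $\alpha^\perp$. On $(\alpha^\perp)^3$ the values of $E$ are invariant under the $SL_2$ of $\alpha$, so there $E(e_\alpha,e_{-\alpha})=\frac12E(\alpha,\alpha)$. The sum now vanishes by (\ref{e-design}).

\emph{Step 4.} By Step 3 and (\ref{e-144}), $F=F_{\omega_2}$. Let $q$ be a quartic covariant with values in the simple module $V_{\omega_2}$. Its restriction to the subalgebra $\mathfrak{sl}_2$ of a root $\alpha$ is given by an $SL_2$-map from $S^4\mathfrak{sl}_2$ to the $E_7$-invariants of $V_{\omega_2}$. The summands of $S^4\mathfrak{sl}_2$ have highest weights $4\alpha$, $2\alpha$ and $0$. The first two are not weights of $V_{\omega_2}$. Also, $V_{\omega_2}$ has no non-zero $E_7\cdot SL_2$-fixed vector, because the spherical weights of this symmetric subgroup are generated by $\omega_1,\omega_6,2\omega_7,2\omega_8$, \cite{Kr}. Hence $q(\alpha)=0$.

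So $F$ vanishes whenever $v_4$ is a root. On $\t^4$, write $F=h+(v_4,v_4)p$ with $h$ harmonic in $v_4$. By ($*$), $p=0$. Therefore $F|_{\t^4}\in\cH$ and
$$\langle F,F\rangle=\langle F|_{\t^4},\Phi\rangle=F(\delta)=0.\qedhere$$
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(3):}
A factor $E_8$ is a direct factor, so we may take $G=E_8$ and $N=4$. Let $Q$ be the cokernel over $\Z$, as in Section \ref{s_main}. Choose $f\in\C[\T^4]^W$ whose lowest Taylor term at the identity, in exponential coordinates, is $\Phi$. Suppose that $uf$ extends to $G^4$ for some $u\in(\C[\T]^W)^{\otimes4}$ with $u(1)=1$. Then the Taylor term of degree $16$ of the extension is a $G$-invariant restricting to $\Phi$, which we have shown to be impossible.

So the support of $Q$ contains the generic point of the identity section of $(\T/W)^4$ over $\Z$. Being closed, it contains the whole section. Hence $Q\otimes k\neq0$ for every field $k$.
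\qed

\end{document}
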